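\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\bR}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\lin}{\mathrm{lin}}
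\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\title{Local systems on open rigid spaces\\ and numerically flat parabolic $v$-bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a proper rigid space over $\Cp$, Mann and Werner identified local systems with integral models with those $v$-vector bundles which have a lattice that becomes trivial modulo every $p^n$ on a proper cover. We extend this equivalence, and its descent property, to non-proper spaces, and we replace the lattice by a numerical condition. If $U$ is the complement of a simple normal crossings divisor in a smooth proper rigid space, then the continuous $\Cp$-representations of $\pi_1(U)$ are equivalent to the numerically flat parabolic $v$-bundles. The space need not be algebraic and the local monodromy is arbitrary. On a punctured curve the condition is semistability of degree zero, which gives a $p$-adic analogue of Simpson's theorem for noncompact curves. \textbf{2020 MSC:} 14G45, 14G22, 14H60.
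\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $X$ be a proper rigid space over $\Cp$. The main theorem of Mann and Werner \cite[Theorem 0.1]{MW} gives an equivalence $\Delta$ from the $v$-vector bundles with properly trivializable reduction modulo all $p^n$ to the $\Cp$-local systems with integral models. It also shows that, for normal $X$, membership in the first category descends along proper surjections. Properness enters at every step, and to apply the theorem one must first find a suitable lattice. In this paper we treat spaces which are not proper, and we construct the lattice.

The earlier criteria concern proper spaces. Deninger--Werner \cite{DW} and W\"urthen \cite{Wu} assume a model with numerically flat reduction, and Xu \cite{Xu} characterizes the Higgs bundles on a curve which come from representations by a similar reduction condition. The image of the category of representations is understood in rank one and on abeloids (see \cite[\S1.1]{Heu25} and \cite{HMW}), and on curves it is open \cite{HX}. Faltings \cite{Fal} asked whether on a curve it contains all semistable objects of degree zero. Xu and Zhu \cite{XZ} recently treated nilpotent Higgs fields in rank two, for a suitable lift of the curve. Over $\mathbb C$, the passage from compact to open varieties is due to Simpson \cite{Sim} for curves and to Mochizuki \cite{Moc} in general.

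Let $X$ be connected, smooth and proper over $\Cp$, let $D\subset X$ be a simple normal crossings divisor, and put $U=X\setminus D$. A $v$-bundle on $U$ cannot determine a representation: all Kummer characters of $\pi_1(\mathbb G_m)$ give the trivial bundle. As over $\mathbb C$, one needs a parabolic structure. We encode it by working on the infinite root stack $\cX$ of $(X,D)$. A \emph{parabolic $v$-bundle} is a finite locally free module over the structure sheaf $\cO$ of $\cX_v$. A continuous representation $\rho$ of $\pi_1(U)$ defines a local system $\LL_\rho$ on $\cX$, and these are exactly the local systems on $\cX$ with integral models.

We call a bundle $E$ \emph{nef} if, on a fixed overconvergent cover, its symmetric powers have local generators whose Fubini--Study metrics agree up to an arbitrarily small error. It is \emph{weakly positive} if the generators are only required to generate generically, and \emph{numerically flat} if $E$ and $\det E^\vee$ are nef (Definition~\ref{def:nef}). Our main result is the following.

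\begin{theorem}\label{thm:main}
Let $(X,D)$ be as above.
\begin{enumerate}[(i)]
\item The functor $\rho\mapsto\LL_\rho\otimes_{\Cp}\cO$ is an equivalence from the continuous finite-dimensional $\Cp$-representations of $\pi_1(U)$ to the numerically flat parabolic $v$-bundles. Its quasi-inverse $\Delta$ respects sums, tensor products, internal homs and exterior powers.
\item A parabolic $v$-bundle $E$ is numerically flat as soon as $E$ and $\det E^\vee$ are weakly positive.
\item Let $(Y,D_Y)$ be a second such pair, and let $f\colon Y\to X$ satisfy $f^{-1}(D)\subset D_Y$. If $E$ is numerically flat, then so is $f^*E$, and $\Delta(f^*E)=f^*\Delta(E)$.
\item If moreover $f$ is surjective and $f^*E$ is numerically flat, then so is $E$.
\end{enumerate}
\end{theorem}

In (iv) the map $Y\setminus D_Y\to U$ need not be proper or surjective. The local monodromy in (i) may have infinite order and need not be quasi-unipotent, so these representations do not in general extend to any finite cover of $X$. In dimension one the condition takes its classical form.

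\begin{theorem}\label{thm:curves}
If $X$ is a curve, then a parabolic $v$-bundle comes from a continuous representation of $\pi_1(U)$ if and only if it is semistable of degree zero.
\end{theorem}

For example, every hyperbolic curve over $\overline\Q_p$, proper or not, has a Hodge--Tate period map (Example~\ref{ex:HT}). Singular spaces are covered as follows.

\begin{corollary}\label{cor:normal}
Let $U_0$ be a connected normal Zariski open subset of a proper rigid space over $\Cp$, and let $\pi\colon U=X\setminus D\to U_0$ be a resolution with $(X,D)$ as above. A $v$-bundle $E$ on $U_0$ comes from a continuous representation of $\pi_1(U_0)$ if and only if $\pi^*E$ extends to a numerically flat bundle on $\cX$.
\end{corollary}

The special case $D=\emptyset$ confirms the hope expressed in \cite{MW} that numerically flat bundles on projective varieties admit parallel transport, and it answers Faltings' question positively. A negative answer was announced in the preprint \cite{And}, see \cite[\S1.1]{Heu25}. That claim is incompatible with Theorem~\ref{thm:curves}, and the more recent paper \cite{XZ} treats the question as open. In dimension at least two we do not prove that slope semistability and vanishing Chern classes imply numerical flatness.

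The proof follows the pattern of the theorem of Demailly, Peternell and Schneider \cite{DPS} that numerically flat bundles are filtered by flat ones (see \cite{CDM} for the non-K\"ahler case). We first pass from metrics on symmetric powers to norms on $E$. This is an analogue of Berndtsson's theorem \cite{Ber}, and it uses the perfectoid test ideals of Ma and Schwede \cite{MS}. A limit of these norms gives a subbundle with a flat metric. We then show that the Frobenius iterates of this metric recur, which produces a lattice that is trivial modulo a pseudo-uniformizer on a finite \'etale cover. This pigeonhole argument goes back to Lange and Stuhler \cite{LS}, and it also underlies \cite{DW} and the Higgs--de Rham flow \cite{LSZ}. The compactness it needs comes from a form of Tate--Sen theory which is uniform in the norm. Along $D$ the Galois orbits are not Zariski dense, so sections may degenerate there. Proposition~\ref{prop:harnack} removes this degeneration by going down a bounded number of levels in the Kummer tower.

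Section~\ref{sec:root} introduces the objects and proves descent. Sections~\ref{sec:toric} and~\ref{sec:norms} contain the local estimates. Section~\ref{sec:sym} treats symmetric powers, and Section~\ref{sec:gauge} constructs the subbundle and its metric. Theorem~\ref{thm:main} is proved in Section~\ref{sec:locsys} and Theorem~\ref{thm:curves} in Section~\ref{sec:curves}.

\medskip\noindent\textbf{Notation and conventions.} We write $C=\Cp$, and $\mathfrak m$ for the maximal ideal of $\cO_C$. Points have rank one, and interiors are taken in the Berkovich topology. For a point $x$, let $\Omega_x$ be a completed algebraic closure of $\cH(x)$, with Galois group $G_x$. Rings of functions carry the supremum norm, and all norms are ultrametric. For quantities depending on an integer $n$, we write $u\lesssim v$ if $u\le e^{c/p^n}v$ for all $n\ge n_0$. Here $c$ and $n_0$ may depend on the spaces, bundles, groups and finite sets of points in question, but not on functions, sections or norms. We write $u\approx v$ if $u\lesssim v\lesssim u$.

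\section{Some Background on Root Stacks}\label{sec:root}

Let $\cX$ be the $v$-stack over $X^\diamond$ which parametrizes compatible systems of roots of all orders of the pairs $(\cO(D_j),1)$, where the $D_j$ are the components of $D$. Locally $X$ has \'etale coordinates with $D=\{T_1\cdots T_d=0\}$. Extracting all roots of the $T_j$ gives an affinoid perfectoid space, and $\cX$ is locally its quotient by $\widehat\Z(1)^d$. The map $\cX\to X$ is an isomorphism over $U$. It is surjective with surjective diagonal, so sections and subobjects of sheaves pulled back from $X$ descend. The same holds for the maps between such stacks which forget some of the roots. A morphism $f$ as in Theorem~\ref{thm:main}(iii) induces a map $\cY\to\cX$, which is surjective if $f$ is.

By the local description, bundles on $\cX$ are the vector bundles on the pro-Kummer-\'etale site of $(X,D)$, and finite \'etale covers of $\cX$ are the finite Kummer \'etale covers. The almost cohomology of $\cO^+/p$ is computed on both sites by the same \v Cech complex. We use two results of \cite{DLLZ}. Finite Kummer \'etale covers are equivalent to finite \'etale covers of $U$ (Proposition 4.2.1). For an $\mathbb F_p$-local system $\LL$, the map $H^i(\LL)\otimes\cO_C/p\to H^i(\LL\otimes\cO^+/p)$ is an almost isomorphism (Theorem 6.2.1).

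Let $\wt\cX\to\cX$ be the universal pro-finite-\'etale cover, a torsor under $\pi_1(U)$. A bundle is \emph{pro-finite-\'etale} if it is trivial on $\wt\cX$. The next lemma adapts arguments of \cite{Wu} and \cite[Theorem 5.2]{Heu22}.

\begin{lemma}\label{lem:pfe}
\begin{enumerate}[(i)]
\item The functor $\rho\mapsto\LL_\rho\otimes\cO$ is a tensor equivalence onto the pro-finite-\'etale bundles, with quasi-inverse $\Delta(E)=E(\wt\cX)$.
\item Let $\cE$ be a finite locally free $\cO^+$-module and $\varpi\mid p$ a pseudo-uniformizer. If $\cE/\varpi$ is free on a finite \'etale cover, then $\cE[1/p]$ is pro-finite-\'etale.
\item Pro-finite-\'etale bundles are closed under direct summands and extensions.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply the comparison theorem to all finite \'etale covers and pass to the limit. This shows that $H^0(\wt\cX,\cO^+/\varpi)$ is almost $\cO_C/\varpi$ and that $H^1(\wt\cX,\cO^+/\varpi)$ is almost zero. Hence $\cO(\wt\cX)=C$. Descent gives (i) and the claim on summands.

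In (ii), lift a basis of $\cE/\varpi$ on $\wt\cX$ modulo $\varpi^2,\varpi^3,\dots$. Each step costs a factor in $\mathfrak m$ of absolute value as close to $1$ as we like. So $\pi$ times the basis lifts to $\cE$, for some $\pi$ with $|\pi|>|\varpi|$. The lift is a basis of $\cE[1/p]$.

Finally, $\cX$ is qcqs, so a multiple of any extension class between $\LL_\rho\otimes\cO$ and $\LL_{\rho'}\otimes\cO$ comes from an extension of integral models which splits modulo $p$. Now (ii) applies.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $f$ be as in Theorem~\ref{thm:main}(iv). If $f^*E$ is pro-finite-\'etale, then so is $E$.
\end{proposition}
\begin{proof}
We follow \cite{MW}. The stack $\wt\cY\times_\cX\wt\cY$ is a cofiltered limit of stacks which, locally over $Y\times_XY$, are quotients of finite spaces by finite groups. Their coarse spaces are proper and have the same sections of $\cO^+/p^n$. These sections are locally constant by \cite[Theorem 4.5]{MW}. So the descent cocycle of the trivial bundle $E|_{\wt\cY}$ has entries in the constant sheaf $C$. It defines a local system $\LL$ on $\cX$ with $\LL\otimes\cO=E$, which has an integral model on $\cY$. Over $U$ this model descends to $f^{-1}(U)$. Integral models descend along proper surjections onto normal spaces \cite[Theorem 0.2]{MW}, so $\LL|_U$ has an integral model $\mathcal L$.

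It remains to extend $\mathcal L$ to $\cX$. Integral models exist \'etale locally on the perfectoid charts \cite[Lemma 3.10]{MW}. Intersecting finitely many conjugates, we cover $X$ by connected affinoids $V$ such that $\LL$ has a model $\mathcal L_0$ on $\cX|_V$. As $V\setminus D$ is connected, $\mathcal L$ is given there by a locally constant subsheaf of some $p^{-n}\mathcal L_0/p^n\mathcal L_0$. The latter is constant on a connected finite Kummer \'etale cover of $V$, which stays connected over $V\setminus D$. Hence $\mathcal L$ extends uniquely.
\end{proof}

\begin{definition}\label{def:nef}
A bundle $E$ on $\cX$ is \emph{weakly positive} if there are finitely many affinoids $O_i\subset X$, whose interiors cover $X$, with the following property. For every $\eps>0$ there are an integer $m\ge1$, pro-finite-\'etale covers $Y_i\to\cX|_{O_i}$ and finite sets $\cS_i\subset\Sym^mE(Y_i)$ such that the functions $\phi_i=\max_{s\in\cS_i}|s|^{1/m}$ on the geometric fibres of $E^\vee$ satisfy:
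\begin{enumerate}[(a)]
\item $\phi_i\le e^\eps\phi_j$ over $Y_i\times_\cX Y_j$, for all $i$ and $j$;
\item over a dense Zariski open subset of $X$, each $\phi_i$ vanishes only on the zero section.
\end{enumerate}
It is \emph{nef} if one can take all of $X$ in (b). It is \emph{numerically flat} if $E$ and $\det E^\vee$ are nef.
\end{definition}

This is the definition of \cite{DPS} with the lower curvature bound $-\eps\omega$ written in local potentials. Both properties pass to direct sums.

\begin{example}\label{ex:nef}
(a) A pro-finite-\'etale bundle is numerically flat. Take $m=1$, and let $\cS_i$ be a basis of a $\pi_1(U)$-stable lattice in $E(\wt\cX)$.

(b) Let $X$ be projective and let $E$ be an algebraic bundle which is nef in the usual sense. For $H$ ample there are globally generated bundles $\Sym^mE\otimes H^k$ with $k/m$ arbitrarily small. So $E$ is nef in our sense, for any cover $(O_i)$ which trivializes $H$.
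\end{example}

\section{Decompletion of Toric Affinoids}\label{sec:toric}

In this section and the next, $K$ is either $C$ or a finite extension of $\Q_p$. A \emph{toric affinoid} is an affinoid $V=\Spa R$ with a map to $\Spa K\langle T_1,\dots,T_d\rangle$ which is a composite of rational embeddings and finite \'etale maps. Put
\[
R_n=R\otimes_{K\langle T\rangle}K(\zeta_{p^n})\langle T^{1/p^n}\rangle .
\]
The completion $A$ of $\bigcup R_n$ is perfectoid, and we write $\wt V=\Spa A$. It carries an action of $G=\Gamma\rtimes\Gal(K(\zeta_{p^\infty})/K)$, where $\Gamma=\Z_p(1)^d$. For an open subgroup $H\subset G$ put $\delta_H(f)=\sup_{\gamma\in H}\|\gamma f-f\|$.

Multi-indices have entries in $\Z[1/p]$. If $K\ne C$ they have an additional entry $\alpha_0$, and $T_0^{1/p^n}$ means $\zeta_{p^n}$. For large $n$, every $f\in A$ has a unique \emph{expansion of level $n$},
\[
f=\sum_{0\le\alpha_j<p^{-n}}f_\alpha T^\alpha,\qquad f_\alpha\in R_n,\quad f_\alpha\to0 ;
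\]
see \cite[Lemma 4.5]{Sch13} and \cite[\S6.1]{DLLZ}. The map $f\mapsto f_0$ commutes with $G$.

Let $\zeta=(1,\zeta_p,\dots)\in A^\flat$. Rational subsets and finite \'etale covers descend from completed perfections. So $A^\flat$ is the completed perfection of an affinoid algebra $\bR$, \'etale over the polydisc over $C^\flat$ if $K=C$, and over the field of norms of $K(\zeta_{p^\infty})$ otherwise. The $T_j$, including $T_0=\zeta$ if $K\ne C$, form a $p$-basis of $\bR$. The group $G$ preserves $\bR$, and $\gamma T_j=\zeta^{a_j(\gamma)}T_j$ with $a_j(\gamma)\in\Z_p$.

\begin{lemma}\label{lem:charp}
Let $H\subset G$ be open. There is a constant $c$ such that for all $y\in A^\flat$:
\begin{enumerate}[(i)]
\item $y=\sum_{0\le\alpha_j<1}y_\alpha T^\alpha$ with $y_\alpha\in\bR$ tending to $0$ and $\|y_\alpha\|\le e^c\|y\|$;
\item $\dist(y,\bR^{1/p^n})\le e^{c/p^n}\delta_H(y)$ for all $n\ge0$.
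\end{enumerate}
\end{lemma}
\begin{proof}
As in \cite{Ax}, it suffices to treat the single step $\bR\subset\bR^{1/p}$: by Frobenius the $n$-th step then costs $e^{c/p^n}$, and these factors have a convergent product. For one step, (i) is the open mapping theorem.

For (ii), let $\gamma$ have all $a_j(\gamma)\in p^m\Z_p$, and let $\theta$ be the norm of $\gamma-1$ on $\bR$. Since $\bR$ is topologically finitely generated, $\theta\to0$ as $m\to\infty$. Expanding in the $p$-basis over $\bR^p$ gives $\theta\le e^c\max(\theta^p,|\zeta-1|^{p^m})$. So $\theta<|\zeta-1|^{p^{m-1}}$ for large $m$. Now let $y=\sum y_\alpha T^\alpha\in\bR^{1/p}$. For $\alpha\ne0$ choose such a $\gamma\in H$ with $\langle a(\gamma),\alpha\rangle$ of valuation $m-1$. The coefficient of $T^\alpha$ in $\gamma y-y$ is $\zeta^{\langle a(\gamma),\alpha\rangle}\gamma y_\alpha-y_\alpha$, of norm $|\zeta-1|^{p^{m-1}}\|y_\alpha\|$. Conclude by (i).
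\end{proof}

Write $y^{[n]}=(y^{1/p^n})^\sharp$. This map is multiplicative, it is additive up to a relative error $|p|$, and $\|y^{[n]}\|=\|y\|^{1/p^n}$. Every $f\in A$ is within $|p|^{1/2}\|f\|$ of some $y^{[n]}$.

\begin{proposition}\label{prop:dec}
Let $f=\sum f_\alpha T^\alpha$ be the expansion of level $n$ of $f\in A$.
\begin{enumerate}[(i)]
\item $\|f_\alpha\|\lesssim\|f\|$.
\item If $n$ is large and $f\in R_n$, then $\|f-y^{[n]}\|\le|p|^{1/4}\|f\|$ for some $y\in\bR$.
\item If $f_0=0$, then $\|f\|\lesssim\delta_H(f)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that for large $n$ and all $y\in\bR$,
\begin{equation}\label{eq:close}
\dist(y^{[n]},R_n)\le|p|^{1/2}\|y^{[n]}\| .
\end{equation}
Fix a large $n_1$. Approximating the images of finitely many topological generators of $\bR$, we find $m\ge n_1$ with $\dist(y^{[n_1]},R_m)\le|p|^{3/4}\|y^{[n_1]}\|$ for all $y\in\bR$. For $n\ge m$, Lemma~\ref{lem:charp}(i) writes $y^{1/p^n}$ as a sum of terms $y_\alpha^{1/p^{n_1}}T^\alpha$, with $p^n\alpha$ integral and $\|y_\alpha^{[n_1]}\|\le e^{c/p^{n_1}}\|y^{[n]}\|$. This gives \eqref{eq:close}.

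Now approximate $f$ by $y^{[n]}$ with $y\in A^\flat$, expand $y$ by Lemma~\ref{lem:charp}(i), and apply \eqref{eq:close} to each $y_\alpha$. We get $f=\sum g_\alpha T^\alpha+f'$ with $g_\alpha\in R_n$, $\|g_\alpha\|\lesssim\|f\|$ and $\|f'\|\le|p|^{1/3}\|f\|$. Iteration and uniqueness of the expansion give (i). Since $f_0=g_0+f_0'$, they also give (ii).

By Lemma~\ref{lem:charp}(ii) for $\bR$ and by \eqref{eq:close}, we have $\dist(f,R_n)\lesssim\max(\delta_H(f),|p|^{1/2}\|f\|)$. If $f_0=0$, then $\|f\|\lesssim\dist(f,R_n)$ by (i). This proves (iii).
\end{proof}

We use almost purity \cite[Theorem 7.9]{Sch12} in the following form. Let $A\to B$ be a finite \'etale cover of perfectoid algebras, and let $\eta>0$. Then there are $b_j,b_j'\in B$ of norm at most $e^\eta$ with
\begin{equation}\label{eq:trace}
f=\sum_j b_j\Tr(b_j'f)\qquad\text{for all }f\in B ,
\end{equation}
and there is an element of norm at most $e^\eta$ and trace $1$. In particular, for a pro-finite Galois cover with group $H$ we have
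\begin{equation}\label{eq:ax}
\dist(f,A)\le\delta_H(f).
\end{equation}

For a rational subset $V\subset V'$ we write $V\Subset V'$ if the reduction of $R'$ has finite-dimensional image in the reduction of $R$. This holds when $V$ lies in the interior of $V'$ inside a proper space. The reduction of $A$ is integral over those of $R$ and $\bR$, so the condition passes to $R_n'\to R_n$ and to $\bR'\to\bR$. These maps are then completely continuous. Thus the image of the unit ball lies in a set $\{\sum a_jb_j:|a_j|\le1\}$ with $b_j\to0$.

\begin{proposition}\label{prop:harnack}
Let $K=C$, let $V\Subset V'$ with $V$ connected, and let $a>0$. There is an integer $t$ such that the following holds for large $n$. Let $f\in R_n'$ satisfy $\|f\|_{V'}\le1$ and $\|f\|_V\ge e^{-a/p^n}$. Suppose that $f=\sum u_jf_j$ is a finite sum with $u_j\in A^\circ$ and $f_j\in R_{n-t}$. Then there is a finite relation
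\[
1=\sum_{j,\ \gamma\in\Gamma}h_{j,\gamma}\,\gamma(f_j),\qquad h_{j,\gamma}\in A,\quad\|h_{j,\gamma}\|\lesssim1 .
\]
The constants depend only on $V$, $V'$ and $a$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:dec}(ii), $f$ is within $|p|^{1/4}$ of $y^{[n]}$ for some $y$ in the unit ball of $\bR'$ which has norm at least $e^{-a}$ in $\bR$. We claim that there are $\beta\in\mathbb N^d$ and $c$, independent of $y$, and a finite relation
\begin{equation}\label{eq:bezout}
T^\beta=\sum h_\gamma\,\gamma(y),\qquad h_\gamma\in\bR,\quad\|h_\gamma\|\le e^c .
\end{equation}
Granting this, $T^{\beta/p^n}$ is within $|p|^{1/5}$ of $\sum h_\gamma^{[n]}\gamma(u_j)\gamma(f_j)$. Choose $t$ with $p^t>\max\beta_j$, and take the coefficient of $T^{\beta/p^n}$ in the expansion of level $n-t$. This operation is $R_{n-t}$-linear and has norm $\lesssim1$. It gives a relation of the required form whose sum is within $|p|^{1/6}$ of $1$. Divide by this unit.

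We prove the claim in three steps. First let $F/C^\flat$ be a complete extension and $0\ne y\in\bR\widehat\otimes F$. Suppose that all $\gamma(y)$ vanish at a point $z$ with $T_1\cdots T_d(z)\ne0$. Enlarging $F$, we may assume that $z$ is rational, so that $T$ identifies a neighbourhood of $z$ with a polydisc. There the orbit $\Gamma z$ contains a product of $d$ infinite sets, which is Zariski dense. So all $\gamma(y)$ vanish on the component of $z$. As $\Gamma$ is transitive on the components, $y=0$, a contradiction. By the Nullstellensatz, the ideal generated by the $\gamma(y)$ contains some $T^\beta$.

Second, this property survives small perturbations. Choose $\gamma_j\in\Gamma$ which multiplies $T_j$ by some $q_j\ne1$ and fixes the other coordinates. Take it so close to $1$ that it is trivial on $\bR/T_j$, which is possible by \'etaleness. The operator $\Theta=\prod_j\prod_{0\le\nu<\beta_j}(\gamma_j-q_j^\nu)$ maps $\bR$ into $T^\beta\bR$. Moreover $T^{-\beta}\Theta$ is bounded and sends $T^\beta$ to a nonzero constant. So for $g$ close enough to $T^\beta$, the element $\Theta g$ is $T^\beta$ times a unit whose inverse has bounded norm.

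Third, write $y=\sum a_jb_j$ with $|a_j|\le1$ and a fixed sequence $b_j\to0$. Every point $\mathbf a$ of the compact Berkovich spectrum of $C^\flat\langle a_1,a_2,\dots\rangle$ gives an element $y_{\mathbf a}\in\bR\widehat\otimes\cH(\mathbf a)$, whose norm is continuous in $\mathbf a$. If this norm is at least $e^{-a}$, the first step gives a relation \eqref{eq:bezout} over $\cH(\mathbf a)$. Approximate its coefficients by elements of $\bR\otimes C^\flat(a_1,a_2,\dots)$. We get an approximate relation with bounded coefficients on a neighbourhood of $\mathbf a$. By the second step it gives an exact one, with a uniform bound, at all $C^\flat$-points of that neighbourhood. Finitely many such neighbourhoods suffice.
\end{proof}

\begin{lemma}\label{lem:montel}
Let $K\ne C$, let $V\Subset V'$, let $H\subset G$ be open, and let $a>0$. Let $f_n\in A'^\circ$ satisfy $\delta_H(f_n)\le e^{-a/p^n}$ for large $n$. Then every infinite set of indices has an infinite subset in which
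\[
\|f_{n'}^{\,p^{n'-n}}-f_n\|_V\le e^{(1-a)/p^n}\qquad\text{whenever }n<n' .
\]
\end{lemma}
\begin{proof}
Approximate $f_n$ within $|p|^{1/2}$ by $y_n^{[n]}$. For large $n$ we have $\delta_H(y_n)\le e^{-a}$. By Lemma~\ref{lem:charp}(ii), all these $y_n$ are within $e^{1-a}$ of a bounded subset of $\bR'^{1/p^m}$, for one fixed $m$. The field of norms is locally compact, so this subset has precompact image in $\bR^{1/p^m}$. Hence infinitely many $y_n$ are within $e^{1-a}$ of each other on $V$.
\end{proof}

\section{Invariant Norms}\label{sec:norms}

A point is \emph{divisorial} if it is the only Shilov point of some affinoid subdomain. All Shilov points of affinoid subdomains are divisorial. A divisorial point lies in every dense Zariski open subset.

Let $x$ be a divisorial point of a toric affinoid $V$. Shrink $V$ until $x$ is its only Shilov point. The points of $\wt V$ over $x$ then correspond to the Shilov points of $\bR$, so they are finite in number. Fix one of them. Let $L_\infty$ be its completed residue field, and let $L_n\subset L_\infty$ be the completed fraction field of the image of $R_n$. Proposition~\ref{prop:dec}(i) and (iii) hold for $L_n\subset L_\infty$: invert the nonzero elements of $R$, complete, and project to one factor. Any finite extension of $\cH(x)$ is the residue field of a divisorial point of another toric affinoid, so we may pass to such extensions.

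Consider a semilinear action of an open subgroup $H\subset G$ on $L_\infty^r$. Call it \emph{triangular} if its matrices are upper triangular, have entries in some $L_m$, and have diagonal entries $\chi_j(\gamma)$ with $|\chi_j(\gamma)-1|\le|p|$. The point of the following variant of the Tate--Sen method \cite{BC} is that its constants do not depend on the norm.

\begin{proposition}\label{prop:basis}
Fix a triangular action. For large $n$, every $H$-invariant norm on $L_\infty^r$ has a basis $v_1,\dots,v_r\in L_n^r$ with $\|\sum f_jv_j\|\approx\max|f_j|$ for all $f_j\in L_\infty$.
\end{proposition}
\begin{proof}
Let $W=L_\infty^{r-1}\subset L_\infty^r$. By induction $W$ has such a basis $v_1,\dots,v_{r-1}$, in which the action is still upper triangular with diagonal entries $\chi_j$. Its matrix entries are $\lesssim1$. Let $\pr$ be the map $f\mapsto f_0$, applied to each coordinate. It commutes with $H$ and has norm $\lesssim1$ on $W$.

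Let $w=\sum w_jv_j\in W$ satisfy $\pr w=0$, and put $\delta=\sup_\gamma\|\gamma w-\chi_r(\gamma)w\|$. Proposition~\ref{prop:dec}(iii) gives
\[
|w_j|\lesssim\delta_H(w_j)\lesssim\max(\delta,\,|pw_j|,\,|w_{j+1}|,\dots,|w_{r-1}|).
\]
By descending induction on $j$ we get $\|w\|\lesssim\delta$.

Choose $v$ with last coordinate $1$ and $\|v\|\lesssim\dist(v,W)$, and take $w=v-\pr v$. The vector $\gamma v-\chi_r(\gamma)v$ lies in $W$ and has norm at most $\|v\|$. Its image under $1-\pr$ is $\gamma w-\chi_r(\gamma)w$. So $\|w\|\lesssim\|v\|$, and therefore $\|\pr v\|\lesssim\dist(\pr v,W)$. Let $v_r$ be $\pr v$ times a power of $\zeta_{p^n}-1$, chosen so that $\|v_r\|\approx1$.
\end{proof}

Let $\cA$ be the group of isometric $K$-automorphisms of $\Omega_x$, with the topology of pointwise convergence. It contains $G_x$, and it acts on $\Omega_x^r$ coordinatewise.

\begin{proposition}\label{prop:rigid}
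Let $\|\cdot\|$ be a norm on $\Omega_x^r$ which is invariant under an open subgroup of $G_x$.
\begin{enumerate}[(i)]
\item For every $a>0$ there is a neighbourhood of $1$ in $\cA$ such that, for all large $n$, its elements $\tau$ satisfy $\|\tau v-v\|\le e^{-a/p^n}\|v\|$ for all $v\in L_n^r$.
\item The norm is invariant under a neighbourhood of $1$ in $\cA$.
\end{enumerate}
\end{proposition}
\begin{proof}
After a finite extension we may assume that the norm is $G_x$-invariant. First consider (i) for the absolute value on $\Omega_x$. As $\bR$ is topologically finitely generated, the norm of $\tau-1\colon\bR\to\Omega_x^\flat$ is at most $e^{-a}$ for $\tau$ near $1$. Proposition~\ref{prop:dec}(ii) gives the estimate on $R_n$, and it passes to quotients and limits. Similarly, for fixed $n$ the norm of $\tau-1$ on $L_n$ tends to $0$ as $\tau\to1$.

In general, let $d_n$ be the norm of $\tau-1$ on $L_n^r$. Write a vector of $L_{n+1}^r$ in the basis of level $n$ from Proposition~\ref{prop:basis}. This gives, for a constant $c$ and any $b>0$,
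\[
d_{n+1}\le e^{c/p^n}\max(d_n,e^{-b/p^{n+1}})
\]
for all $n\ge n_1(b)$ and all $\tau$ in a neighbourhood depending on $b$. We may assume $a\ge2c$, and we take $b=a+pc$. Then $d_n\le e^{-a/p^n}$ implies $d_{n+1}\le e^{-a/p^{n+1}}$. Shrinking the neighbourhood gives the bound for $n=n_1$. This proves (i).

By \eqref{eq:trace}, the bases of Proposition~\ref{prop:basis} satisfy $\|\sum f_jv_j\|\approx\max|f_j|$ for all $f_j\in\Omega_x$. So (i) gives $\|\tau^{\pm1}v\|\lesssim\|v\|$ for all $v\in\Omega_x^r$ and all $\tau$ near $1$. Letting $n\to\infty$ proves (ii).
\end{proof}

\section{From Symmetric Powers to Norms}\label{sec:sym}

Let $\Omega/C$ be complete and algebraically closed. Let $W$ be an $\Omega$-vector space of dimension $r\ge2$ with a trivialization of $\det W$. Consider the functions $\phi=\max_{s\in\cS}|s|^{1/m}$ on $W^\vee$, where $\cS\subset\Sym^mW$ is a finite set with no common zero other than $0$. We also view $\phi$ as a function on the Berkovich space of $W^\vee$.

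\begin{proposition}\label{prop:lin}
One can attach to each $\phi$ a norm $\phi^\lin$ on $W^\vee$, compatibly with isometric automorphisms of $\Omega$ and unimodular isomorphisms of $W$, such that the following holds.
\begin{enumerate}[(i)]
\item If $\phi_1\le e^\eps\phi_2$, then $\phi_1^\lin\le e^{(r+1)\eps}\phi_2^\lin$.
\item Let $A$ be a perfectoid $C$-algebra, let $\cS\subset\Sym^m(A^r)$ be finite, and let $\eps>0$. Fix finitely many geometric points $y$ of $\Spa A$ at which $\cS$ has no common zero other than $0$. Then there is a subset $M\subset A^r$ such that, for each of these points, $\xi\mapsto\sup_{v\in M}|\xi(v(y))|$ lies between $e^{-\eps}\phi_y^\lin$ and $e^\eps\phi_y^\lin$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a unimodular basis $w$ of $W$ put $P_w=\Omega\langle w_1^{1/p^\infty},\dots,w_r^{1/p^\infty}\rangle$. Let $\lambda\in\Z[1/p]$ with $r<\lambda<r+1$. A homogeneous $f\in P_w$ of degree $\lambda$ can be written as $f=\sum_{0\le\alpha_j<1}f_\alpha w^\alpha$, where the $f_\alpha$ are ordinary forms of degree at least $1$. Define
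\[
\psi_{\lambda,w}(\xi)=\sup|\xi(f_\alpha)|,\qquad\xi\in W^\vee ,
\]
where $f$ runs over the elements with $|f|\le\phi^\lambda$ and $f_\alpha$ over their linear coefficients. If $\phi$ lies between $e^{\pm\kappa}\max|w_j|$, then $\psi_{\lambda,w}$ lies between $e^{\pm\lambda\kappa}\max|w_j|$. We show that $\psi_{\lambda,w}$ converges as $\lambda\to r+1$ to a norm which does not depend on $w$. This limit is $\phi^\lin$, and (i) is then clear. By scaling we may assume that $\cS$ has coefficients of norm at most $1$.

\emph{Step 1: there is a finite family $g=(g_i)$ of homogeneous elements of degree $1$ in $P_w^{\flat\circ}$ with $\max|g_i^\sharp|=\phi$.} Modulo a high power $p^N$, write $s\in\cS$ as a finite sum $\sum z_\nu^\sharp$, where the $z_\nu$ are monomials of degree $m$ with coefficients in the tilt. Apply the homogeneous approximation lemma \cite[Lemma 6.5]{Sch12} to the linear form $\sum Z_\nu$, and substitute the $z_\nu$. We obtain $g$, homogeneous of degree $m$, with $\max(|g^\sharp|,|p|^N)=\max(|s|,|p|^N)$ on the polydisc. Since $\phi$ is bounded below where $\max|w_j|=1$, these elements satisfy $\max|g^\sharp|=\phi^m$ for large $N$. Below we only use monomials in these elements with exponents in $\Z[1/p]$. We abbreviate by $g_i$ the formal $m$-th roots, so that $g^\beta$ is defined, and has degree $|\beta|$, whenever the entries of $\beta$ lie in $m\Z[1/p]$. In the situation of (ii), the same construction gives one family over $A^\flat$ which works at all the given points.

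\emph{Step 2: the basic inequality.} Let $w'$ span the same $\cO_\Omega$-lattice as $w$, and let $g$ be as in Step 1 for $w'$. Let $\psi^g_{\mu,w'}\le\psi_{\mu,w'}$ be defined using only the elements $(g^\beta)^\sharp$ with $|\beta|=\mu$. We claim that
\begin{equation}\label{eq:basic}
\psi_{\lambda,w}\le\psi^g_{\mu,w'}\qquad\text{for }r<\mu<\lambda<r+1,\quad\mu\in m\Z[1/p].
\end{equation}
By Andr\'e's flatness lemma \cite[Theorem 7.14]{BS}, there is a perfectoid $P_w^\circ$-algebra $Q^+$, faithfully flat modulo all $p^N$, in which the $w_j'$ have compatible $p$-power roots. Thus $P_{w'}$ maps to $Q=Q^+[1/p]$. Let $f\in P_w$ satisfy $|f|\le\phi^\lambda$. We first show that for every $N$,
\begin{equation}\label{eq:ideal}
\mathfrak mf\subset p^NQ^++\sum_{|\beta|=\mu}(g^\beta)^\sharp Q^+ .
\end{equation}

Choose $\lambda'\in m\Z[1/p]$ with $\mu<\lambda'<\lambda$. Put $\theta=(1-\mu/\lambda')/2$, and choose $0\ne t\in C^\flat$ with $|t|^\theta\le|p|^N$. Let $\mathfrak a\subset Q^{\flat\circ}$ be generated by $t$ and the $g_i^{\lambda'}$. Repeated use of \cite[Corollary 6.7(i)]{Sch12} writes $f$ modulo $p^N$ as a finite sum of elements $h^\sharp$ with $|h|\le|\mathfrak a|$ pointwise. After multiplication by an element of $\mathfrak m$ we may assume $|h|<|\mathfrak a|$. The rational subset $\{|\mathfrak a|\le|h|\}$ is then empty, so $t$ is a unit in $Q^{\flat\circ}[\mathfrak a/h]$. As $t\in\mathfrak a$, clearing denominators shows that $h$ is integral over the ideal $\mathfrak a$. Hence $h^q\in\mathfrak a^{q-l}$ for a fixed $l$ and all large powers $q$ of $p$.

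Taking $q$-th roots gives $h=\sum x_\nu$, where each $x_\nu$ is divisible by some $t^{\beta_0}g^{\lambda'\beta}$ with $\beta_0+|\beta|=1-l/q\ge1-\theta$. We have $h^\sharp\equiv(\sum x_\nu^{[N]})^{p^N}$ modulo $p^N$. Each term of this power is divisible by some $(t^{\beta_0}g^{\lambda'\beta})^\sharp$ with the same value of $\beta_0+|\beta|$. So either $\beta_0\ge\theta$ or $\lambda'|\beta|\ge\mu$, which proves \eqref{eq:ideal}.

Now fix $\xi$. Let $J\subset\cO_\Omega[w]=\cO_\Omega[w']$ be the ideal of polynomials without constant term whose linear part $v$ has $|\xi(v)|\le\psi^g_{\mu,w'}(\xi)$. Each $(g^\beta)^\sharp$ in \eqref{eq:ideal} lies in $(J,p^N)P_{w'}^\circ$. By faithful flatness, $\mathfrak mf\subset(J,p^N)P_w^\circ$. So $\mathfrak mf_\alpha\subset(J,p^N)$ for all $\alpha$ and $N$, which is \eqref{eq:basic}.

\emph{Step 3: the limit.} By \eqref{eq:basic}, the norms $\psi_{\lambda,w}$ decrease with $\lambda$. They are bounded below, so their determinants converge, and hence they converge uniformly. By \eqref{eq:basic} again, the limit depends only on the lattice spanned by $w$, and it is also the limit of the $\psi^g_{\mu,w}$.

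If $w_j'=c_jw_j$ with $\prod c_j=1$, then the homogeneous elements of $P_w$ and $P_{w'}$ are the same, and $f_\alpha$ changes by the factor $c^{-\alpha}$. For linear coefficients $|\alpha|=\lambda-1$, so $\alpha\to(1,\dots,1)$ and $|c^\alpha|\to1$ uniformly. By the Cartan decomposition, the limit is independent of $w$.

For (ii), let $M$ consist of the linear coefficients of the $(g^\beta)^\sharp$, for the family over $A^\flat$ and a degree $\mu=|\beta|$ close to $r+1$.
\end{proof}

\section{Generated Metrics}\label{sec:gauge}

We return to a bundle $E$ of rank $r$ on $\cX$. Bundles on affinoid perfectoid spaces are finite projective modules \cite[Theorem 3.5.8]{KL}. Hence $E$ is free on the root cover of a small affinoid neighbourhood of any point. Averaging a basis over a small open subgroup of $\prod_{l\ne p}\Z_l(1)^d$ shows that $E$ descends to the stack of roots of orders $\ell p^n$, for some $\ell$ prime to $p$. From now on we let $\cX$ denote this stack when forming covers and fibre products. Subbundles and quotients of $E$ descend to it as well.

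A \emph{chart} is a toric affinoid $V$ which is a connected component of the cover of such a neighbourhood defined by the $\ell$-th roots of the coordinates. Then $\wt V$ is a pro-finite-\'etale Galois cover of the corresponding part of $\cX$, and $\Gamma$ is open in its group. When we speak of intersections of charts or of the points they contain, we mean their images in $X$. An \emph{atlas} is a finite set of charts whose interiors cover $X$ and whose pairwise intersections are rational in both. A \emph{refinement} is an atlas each of whose charts $V$ satisfies $V\Subset V'$, with the same coordinates, for a chart $V'$ of the first. Arbitrarily fine atlases and refinements exist, as in \cite[Lemmas 5.2 and 5.3]{Sch13} and \cite[\S6.2]{DLLZ}.

We always take charts so small that the bundles under consideration are free on $\wt V$. By Sen theory \cite[\S2]{RC}, $E(\wt V)$ then has a basis in which an open subgroup of $\Gamma$ acts by matrices $g_\gamma$ with entries in some $R_m$. We use such a basis to identify $E(\wt V)$ with $A^r$. Sections then have expansions $s=\sum s_\alpha T^\alpha$ with $s_\alpha\in R_n^r$.

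Any morphism $\lambda\colon E\to\cO$ maps $R_n^r$ to $R_n$ for large $n$. Indeed, let $\lambda_\alpha$ with $\alpha\ne0$ be a coefficient of the row vector $\lambda$. Then $\lambda_\alpha(\zeta'-g_\gamma)=0$ for some $\gamma\in p^n\Gamma$ and some $p$-power root of unity $\zeta'\ne1$. As $g_\gamma$ is close to $1$, this forces $\lambda_\alpha=0$.

The letter $\Sigma$ denotes a finite set of divisorial points of $X$. We assume that it contains the Shilov boundaries of all charts in use and of their pairwise intersections. So a function on $\wt V$ or on $\wt V_1\times_\cX\wt V_2$ attains its supremum over $\Sigma$.

\begin{definition}
A \emph{gauge} on a set of divisorial points is a family of $G_x$-invariant seminorms $\psi_x$ on the geometric fibres $E_x^\vee$. It is a \emph{metric} if all $\psi_x$ are norms. For $v\in E_x$ let $\|v\|\in[0,\infty]$ be the least number with $|\xi(v)|\le\|v\|\,\psi_x(\xi)$ for all $\xi$, or $\infty$ if there is none. For $s\in E(\wt V)$ let $\|s\|_\Sigma$ be the maximum of $\|s(y)\|$ over the geometric points $y$ of $\wt V$ above $\Sigma$.

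The gauge is \emph{$(\Sigma,\eps)$-generated} on $V$ if for every such $y$, lying over $x$, and every $\xi$,
\[
\sup\{|\xi(s(y))|:\|s\|_\Sigma\le1\}\ge e^{-\eps}\psi_x(\xi).
\]
A gauge on all divisorial points is \emph{generated} if, on the charts of one atlas, it is $(\Sigma,\eps)$-generated for all $\Sigma$ and all $\eps>0$. The bundle $E$ is \emph{positive} if, on one atlas, it has a $(\Sigma,\eps)$-generated metric for each $\Sigma$ and each $\eps>0$.
\end{definition}

These properties pass to refinements, direct sums, tensor products, exterior powers and quotient bundles. In particular, if $E$ and $\det E^\vee$ are positive, then so is $E^\vee$.

\begin{proposition}\label{prop:positive}
If $E$ and $\det E^\vee$ are weakly positive, then they are positive, on any atlas subordinate to the covers in Definition~\ref{def:nef}.
\end{proposition}
\begin{proof}
Replacing $E$ by $E\oplus\det E^\vee$, we may assume that $\det E$ is trivial. Fix $\Sigma$ and $\eps$, and pull $\cS_i$ back to a pro-finite Galois cover of $\wt V$. The part of this cover above $\Sigma$ is compact, so $\phi_i$ does not change there if we approximate $\cS_i$ closely by sections on a finite Galois cover. Replace these sections by suitable powers of the elementary symmetric functions of their conjugates. This replaces $\phi_i$ by the maximum of its conjugates, and the new sections are defined on $\wt V$.

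Now apply Proposition~\ref{prop:lin}(ii) at the finitely many points of $\wt V$ above $\Sigma$. For fixed $x$, the norms $\phi_y^\lin$ on $E_x^\vee$, for all charts and all $y$ over $x$, differ by factors of at most $e^{(r+1)\eps}$. Their supremum is a $(\Sigma,(r+4)\eps)$-generated metric.
\end{proof}

\begin{lemma}\label{lem:trunc}
For every gauge on $\Sigma$ and every $s\in E(\wt V)$, the coefficients of level $n$ satisfy $\|s_\alpha\|_\Sigma\lesssim\|s\|_\Sigma$, with constants independent of the gauge.
\end{lemma}
\begin{proof}
The matrices $g_\gamma$ commute for $\gamma$ near $1$. So at each point the action of an open subgroup becomes triangular over a finite extension of the residue field. For metrics the claim now follows from Propositions~\ref{prop:basis} and~\ref{prop:dec}(i). A general gauge $\psi$ is the limit of the metrics $\max(\psi,\eta\psi^0)$ as $\eta\to0$, where $\psi^0$ is a fixed metric.
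\end{proof}

\begin{proposition}\label{prop:split}
Fix an atlas, a refinement, a set $\Sigma$ and a morphism $\lambda\colon E\to\cO$. Let $\psi$ be a gauge which is $(\Sigma,p^{-n})$-generated on the atlas, with $\max_{x\in\Sigma}\psi_x(\lambda)=1$. If $n$ is large, then on every chart $V$ of the refinement there is a section $s$ with $\lambda(s)=1$ and $\|s\|_\Sigma\lesssim1$. In particular $\psi_x(\lambda)\approx1$ for all $x\in\Sigma$.
\end{proposition}
\begin{proof}
Suppose that $V\Subset V'$ contains a point $x\in\Sigma$ with $\psi_x(\lambda)\approx1$. By Lemma~\ref{lem:trunc} there is $s'\in(R_n')^r$ with $\|s'\|_\Sigma\le1$ and $|\lambda(s')|\approx1$ at a point above $x$. Apply Proposition~\ref{prop:harnack} to $f=\lambda(s')=\sum\lambda(s_\alpha')T^\alpha$, using the expansion of level $n-t$. Then $s=\sum h_{\alpha,\gamma}\gamma(s_\alpha')$ has the required properties. It follows that $\psi_{x'}(\lambda)\approx1$ for all $x'\in\Sigma\cap V$. Since $X$ is connected and $\Sigma$ meets every nonempty intersection of two charts, we reach all charts in finitely many steps.
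\end{proof}

\begin{lemma}\label{lem:limit}
Let $V\Subset V'$. For each pair $\nu=(\Sigma,\eps)$ let $\psi^\nu$ be a $(\Sigma,\eps)$-generated gauge on $V'$, and suppose that the $\psi^\nu$ are uniformly bounded on the Shilov boundary of $V'$. Then their pointwise limit $\psi$ along any cofinal ultrafilter exists, and it is $(\Sigma,\eps)$-generated on $V$ for all $\Sigma$ and $\eps$.
\end{lemma}
\begin{proof}
The sections of norm at most $1$ for the various $\psi^\nu$ form a bounded subset of $A'^r$. So the $\psi^\nu$ with $\eps\le1$ are bounded at every divisorial point, and the limit exists.

Fix $\Sigma$, a large $n$, a geometric point $y$ of $\wt V$ over $x\in\Sigma$, and $\xi\in E_x^\vee$. By Lemma~\ref{lem:trunc}, for large $\nu$ there is $s^\nu\in(R_n')^r$, of $\psi^\nu$-norm at most $1$ over $\Sigma$, with $\psi_x^\nu(\xi)\lesssim|\xi(s^\nu(y))|$. On $V$ we can write $s^\nu=\sum a_j^\nu b_j$ with $|a_j^\nu|\le1$ and a fixed sequence $b_j\to0$ in $R_n^r$.

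Give the bounded families $(a^\nu)$ in $C$ the seminorm $\lim|a^\nu|$, and let $B$ be the Banach space spanned by the families $a_j=(a_j^\nu)$. It is of countable type. So for any $\eta>0$ it has a basis $(u_l)$ which is orthonormal up to a factor $e^\eta$. Write $\sum a_j\otimes b_j=\sum u_l\otimes s_l$ with $s_l\in R_n^r$.

Let $\chi$ be a continuous $C$-linear map from $R_n^r$ to a Banach space. Then $\lim|\chi(s^\nu)|$ is the tensor product norm of $\sum a_j\otimes\chi(b_j)$. For finite sums this follows by using nearly orthonormal bases of the span of the $\chi(b_j)$, and the general case follows by continuity. Hence $\lim|\chi(s^\nu)|$ equals $\max_l|\chi(s_l)|$ up to a factor $e^\eta$. Apply this to all maps $s\mapsto\xi'(s(y'))$. We get $\|s_l\|_\Sigma\le e^\eta$ with respect to $\psi$ for all $l$, and $\psi_x(\xi)\lesssim e^\eta|\xi(s_l(y))|$ for some $l$. As $n$ and $\eta$ are arbitrary, the claim follows.
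\end{proof}

\begin{proposition}\label{prop:sub}
\begin{enumerate}[(i)]
\item A nonzero positive bundle has a nonzero generated gauge.
\item Let $E$ have a nonzero generated gauge. Assume that $E^\vee$ is positive or that $\dim X=1$. Then $E$ has a nonzero subbundle, with locally free quotient, which carries a generated metric.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), fix a basis of $E_x^\vee$ at each Shilov point of each chart. Scale the $(\Sigma,\eps)$-generated metrics so that their maximum on these finitely many vectors is $1$. Then apply Lemma~\ref{lem:limit} to a refinement.

For (ii), let $S_x\subset E_x$ be the space of vectors of finite norm, and let $k\ge1$ be the largest dimension of any $S_x$. Let $\Sigma$ contain a point where it is attained. It suffices to find, on a pro-finite-\'etale cover of each chart of some atlas, a subbundle with fibres $S_x$ above $\Sigma$. Indeed, a function on a double intersection which vanishes above $\Sigma$ is zero. So these subbundles descend to a subbundle $S$, which does not depend on $\Sigma$. Sections of finite norm lie in $S$, so the gauge is a generated metric on $S$.

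Suppose that $E^\vee$ is positive. Apply Proposition~\ref{prop:split} to the trace $\Lambda^kE\otimes\Lambda^kE^\vee\to\cO$, using the given gauge on $E$ and a suitably scaled metric on $E^\vee$. On each chart of a refinement we get an endomorphism $\Pi$ of $\Lambda^kE$ of trace $1$, whose image above $x\in\Sigma$ is the line $\Lambda^kS_x$. The identity $\Pi^2=\Pi$ and the Pl\"ucker relations for the image hold above $\Sigma$, hence everywhere. So $\Pi$ defines the subbundle.

Suppose that $\dim X=1$, and let the chart $V$ contain a point $x\in\Sigma$ with $\dim S_x=k$. By Lemma~\ref{lem:trunc} there are $k$ sections in some $R_n^r$, of finite norm, which are independent at a point above $x$. On the corresponding component of $\Spa R_n$ they are independent at all divisorial points. The ring of this component is Dedekind, so the saturation of their span is the required subbundle. In particular $\dim S_{x'}=k$ on $\Sigma\cap V$, and we can continue with the neighbouring charts.
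\end{proof}

\section{From Metrics to Local Systems}\label{sec:locsys}

The following theorem is the only step which uses that $C$ is the completion of $\overline\Q_p$.

\begin{theorem}\label{thm:rec}
A bundle $E$ with trivial determinant and a generated metric is pro-finite-\'etale.
\end{theorem}
\begin{proof}
Fix an atlas on which the metric is generated, and two successive refinements. We denote their charts by $V''\Supset V'\Supset V$. Fix $\Sigma$. We may take the bases of $E(\wt V'')$ unimodular. All charts are defined over a finite extension $K$ of $\Q_p$, although $X$ and $E$ need not be. So $\Gal_K$ acts on $A''$, fixing the roots of the coordinates, and we let it act coordinatewise on $E(\wt V'')=A''^r$.

\emph{Step 1: a Galois invariant metric.} For $x\in\Sigma$ let $\cA_x$ be the group of all isometric automorphisms of $\Omega_x$. Any basis of $E_x$ gives a coordinatewise action of $\cA_x$. A linear automorphism close to $1$ preserves a given norm. Therefore the effect on a given norm of the elements near $1$ does not depend on the basis, and for elements of $G_x$ it agrees with the natural action.

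Choose a metric $\psi^0$ on $\Sigma$ which is defined by finitely generated lattices and dominates the given metric. It is fixed by a neighbourhood of $1$ in each $\cA_x$. Let $\psi$ be the supremum of all gauges $\le\psi^0$ on $\Sigma$ which are $(\Sigma,\eps)$-generated on the charts $V''$ for all $\eps>0$. It is a metric with the same property.

Choose a geometric point $y$ at each of the finitely many points of the $\wt V''$ above $x$. An element $\sigma\in\Gal_K$ near $1$ fixes this point. So $(\sigma f)(y)=\tau_y(f(y))$ for some $\tau_y$ in the absolute Galois group of the corresponding point of the model over $K$. Surjections of profinite groups are open, so we can choose $\tau_y\to1$ as $\sigma\to1$. For two choices $y$ and $y'$, possibly in different charts, $\tau_{y'}^{-1}\tau_y$ is $C$-linear and near $1$. By Proposition~\ref{prop:rigid}(ii) over $C$, it fixes $\psi_x$. Hence $(\sigma\psi)_x:=\tau_y\psi_x$ does not depend on $y$.

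This norm is $G_x$-invariant for $\sigma$ near $1$. Indeed, $\tau_y$ normalizes $G_x$, and on a basis of $E_x$ the semilinear maps $g\circ\tau_y$ and $\tau_y\circ(\tau_y^{-1}g\tau_y)$ are close, uniformly in $g\in G_x$. Moreover $\sigma\psi\le\psi^0$, and $\sigma\psi$ is generated by the $\sigma$-translates of the sections which generate $\psi$. So $\sigma\psi\le\psi$. Both have the same determinant, so they are equal.

Enlarging $K$, we may therefore assume that $\Gal_K$ preserves $\|\cdot\|_\Sigma$ on each $A''^r$. Together with Proposition~\ref{prop:rigid}(ii) over $C$, this shows that $\psi_x$ is fixed by a neighbourhood of $1$ in $\cA_x$. So Section~\ref{sec:norms} applies to $\psi_x$ over $K$, for the coordinatewise action. By Proposition~\ref{prop:split} for $\Lambda^rE=\cO$, with $n\to\infty$, the determinant of $\psi$ is constant on $\Sigma$. We scale it to be $1$. Then the determinant of any $r$ sections of norm at most $1$ is bounded by $1$, on charts and on their double intersections.

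\emph{Step 2: equicontinuous frames.} Let $R_{n,K}''\subset R_n''$ and $A_K''\subset A''$ be the rings attached to the model of $V''$ over $K$. By \eqref{eq:trace}, the sections in $(A_K'')^r$ already generate $\psi$. By Propositions~\ref{prop:basis} and~\ref{prop:dec}(i) over $K$, those in $(R_{n,K}'')^r$ generate it up to a factor $\approx1$. So for each $V'\Subset V''$ there are $r$ such sections of norm at most $1$ whose determinant $f$ has absolute value $\approx1$ at a point of $\wt V'$.

Let $t$ be as in Proposition~\ref{prop:harnack}, and expand these sections over $C$ at level $n-t$. Each has $p^{td}$ coefficients. They lie in $(R_{n,K}'')^r$ and have norm $\lesssim1$. A \emph{frame} is an $r$-tuple consisting of one coefficient of each section, rescaled by a power of $\zeta_{p^n}-1$ of absolute value $\approx1$ so as to have norm at most $1$. We index the frames $s_{\iota,n}$ by a finite set which does not depend on $n$. Expanding $f$ multilinearly and applying Proposition~\ref{prop:harnack}, we obtain on $\wt V'$
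\begin{equation}\label{eq:cover}
1=\sum h_{\iota,\gamma}\,\gamma(\det s_{\iota,n}),\qquad\|h_{\iota,\gamma}\|\lesssim1 .
\end{equation}

\emph{Step 3: recurrence.} On $Z'=\wt V_1'\times_\cX\wt V_2'$ consider the determinants $f_n$ of $r$ sections taken from frames on the two factors. This gives finitely many sequences $(f_n)$, all bounded by $1$. We claim that for every $a>0$ there are arbitrarily large $n<n'$ such that, with $q=p^{n'-n}$,
\begin{equation}\label{eq:rec}
\|f_{n'}^q-f_n\|\le e^{-a/p^n}\quad\text{on }\wt V_1\times_\cX\wt V_2
\end{equation}
for all these sequences and all small charts $V_i\Subset V_i'$.

Put $b=a+3$. Elements of $\Gamma$ near $1$ act at the points above $\Sigma$ through elements of $G_x$ near $1$. By Proposition~\ref{prop:rigid}(i) over $K$, there is therefore an open subgroup $\Gamma'\subset\Gamma$, acting on the second factor, with $\delta_{\Gamma'}(f_n)\le e^{-b/p^n}$ for all large $n$. By \eqref{eq:ax}, $f_n$ is within $e^{(1-b)/p^n}$ of a function $f_n'$ on $Z'/\Gamma'$.

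The space $Z'/\Gamma'$ is finite \'etale over a rational subset of $\wt V_1'$. So it is the tower $\wt W'$ of a toric affinoid $W'$, whose coordinates are roots of those of $V_1'$. Both $W'$ and its part $W\Subset W'$ over $V_1\cap V_2$ are defined over a finite extension $K'$ of $\Q_p$. The space $\wt W'$ has finitely many Shilov points, all above $\Sigma$. Lift them to geometric points $z$ of $Z'$. Elements near $1$ of $\Gamma\rtimes\Gal_{K'}$ act at these points through elements $\tau\in\cA_x$ near $1$. By Proposition~\ref{prop:rigid}(i), these satisfy $|\tau f_n(z)-f_n(z)|\le e^{-b/p^n}$. Hence one open subgroup moves all $f_n'$, for large $n$, by at most $e^{(1-b)/p^n}$. Enlarge $K'$ and use \eqref{eq:ax} again: $f_n'$ is within $e^{(2-b)/p^n}$ of a function on the tower of $W'$ over $K'$. Lemma~\ref{lem:montel}, applied successively to the finitely many sequences, gives \eqref{eq:rec}.

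\emph{Step 4: the lattice.} Put $\rho=p^{-n}$. Below, $c$ denotes various constants independent of $a$, $n$ and $n'$. Let $Y$ be the disjoint union, over all small charts and frames, of the rational subsets $\{|\det s_{\iota,n}|\ge e^{-c\rho}\}$ of $\wt V$. By \eqref{eq:cover}, we can choose $c$ so that $Y\to\cX$ is surjective. For $a>c$, \eqref{eq:rec} gives $|\det s_{\iota,n'}|\ge e^{-c\rho/q}$ on $Y$.

Thus the frames of levels $n$ and $n'$ give two bases $s$ and $s'$ of $E$ on $Y$. Let $g$ and $g'$ be their cocycles on $Y\times_\cX Y$, and write $s=s'h$. Let $(-)^{(q)}$ denote the entrywise $q$-th power, and let subscripts denote the two pullbacks. By Cramer's rule and \eqref{eq:rec},
\[
\|h^{\pm1}\|\le e^{c\rho},\qquad\|g'^{\pm1}\|\le e^{c\rho/q},\qquad\|g'^{(q)}-g\|\le e^{(c-a)\rho},\qquad g'=h_1gh_2^{-1}.
\]
Choose a matrix $h^\flat$ over the tilt of $Y$ whose entrywise sharp is within $|p|^{1/2}$ of $h$. It is invertible, and $\|(h^\flat)^{\pm1}\|\le e^{c\rho}$. Lang's equation $u^\flat=h^\flat(u^\flat)^{(q)}$ has an invertible solution on a finite \'etale cover $Y'$ of $Y$. The equation gives $\|(u^\flat)^{\pm1}\|^{q-1}\le e^{c\rho}$. Put $u=(u^\flat)^\sharp$. Then $\|u^{\pm1}\|\le e^{c\rho/q}$.

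The basis $s'u$ has the cocycle $\kappa=u_1^{-1}g'u_2$. Up to errors of norm at most $e^{c\rho}\max(e^{-a\rho},|p|^{1/2})$, we have
\[
\kappa^{(q)}\equiv(u_1^{(q)})^{-1}g'^{(q)}u_2^{(q)}\equiv u_1^{-1}h_1gh_2^{-1}u_2=\kappa .
\]
Choose first $a$ and then $n$ so large that this error is less than $|\varpi|$, for some pseudo-uniformizer $\varpi\mid p$. The entries of $\kappa$ then lie in $\cO^+$ and are congruent modulo $\varpi$ to locally constant functions with values in $\mathbb F_q$. Exchanging the two factors gives the same for $\kappa^{-1}$. So $\kappa$ defines a lattice $\cE\subset E$, and $\cE/\varpi$ is trivialized by a $\GL_r(\mathbb F_q)$-torsor. Lemma~\ref{lem:pfe}(ii) finishes the proof.
\end{proof}

\begin{corollary}\label{cor:rec}
If $S$ and $\det S^\vee$ have generated metrics, then $S$ is pro-finite-\'etale.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:rec} to $S\oplus\det S^\vee$, and use Lemma~\ref{lem:pfe}(iii).
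\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by induction on the rank that $E$ is pro-finite-\'etale if $E$ and $\det E^\vee$ are positive. In this case $E^\vee$ is positive too. By Proposition~\ref{prop:sub}, $E$ has a subbundle $S\ne0$ with a generated metric. The line bundle $\det S^\vee$ is a quotient of an exterior power of $E^\vee$, so it is positive. Its dual is positive as well, so it has a generated metric by the same proposition. By Corollary~\ref{cor:rec}, $S$ is pro-finite-\'etale. The bundles $E/S$ and $\det(E/S)^\vee=\det S\otimes\det E^\vee$ are positive. By induction and Lemma~\ref{lem:pfe}(iii), $E$ is pro-finite-\'etale.

Together with Proposition~\ref{prop:positive} and Example~\ref{ex:nef}(a), this shows that three conditions are equivalent: $E$ is pro-finite-\'etale; $E$ is numerically flat; $E$ and $\det E^\vee$ are weakly positive. Parts (i)--(iii) now follow from Lemma~\ref{lem:pfe}(i), and (iv) from Proposition~\ref{prop:descent}.
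\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:normal}]
The condition is necessary by Theorem~\ref{thm:main}. Conversely, it gives $\pi^*E=\LL_\rho\otimes\cO$ on $U$. The geometric fibres of $\pi$ are proper and connected, and $\pi^*E$ is trivial on them. Functions on their universal covers are constant \cite[\S3.1]{Wu}, so $\LL_\rho$ is trivial on them too. By proper base change, the reductions of an integral model of $\LL_\rho$ descend to $U_0$. So $\rho$ factors through $\pi_1(U_0)$. The isomorphism with $\pi^*E$ is constant along the fibres of the $v$-cover $\pi$, so it descends as well.
\end{proof}

\section{Application: The Case of Curves}\label{sec:curves}

Let $X$ be a curve. We use potential theory on its Berkovich space \cite{Thu} to define degrees. Let $\Lambda$ be a line bundle on $\cX$ with a generator $\mathbf e$ over $\wt V$. We have $|\gamma\mathbf e/\mathbf e|=1$ for $\gamma$ near $1$. So the geometric mean of the finitely many norms for which some conjugate of $\mathbf e$ has length $1$ is an invariant norm $\|\cdot\|_V$. A unit on a tower has the same absolute value as a unit at some finite level. Hence the functions $\log(\|\cdot\|_V/\|\cdot\|_{V'})$ form a cocycle of harmonic functions. Its class lies in $H^1(X,\mathrm{Harm})=\mathbb R$, and this is $\deg\Lambda$. Equivalently, $\deg\Lambda$ is the total curvature of any norm which differs from the $\|\cdot\|_V$ by piecewise linear functions.

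For an algebraic line bundle twisted by $\cO(\sum a_jD_j)$ with $a_j\in\Q$, this is the usual parabolic degree. We put $\deg E=\deg\det E$. A bundle of degree zero is \emph{semistable} if all its subbundles have degree at most $0$.

\begin{lemma}\label{lem:degree}
A positive line bundle has degree at least $0$.
\end{lemma}
\begin{proof}
Suppose that $\deg\Lambda<0$, and fix the atlas and $\Sigma$. Solving the Laplace equation, we find a norm $h$ on $\Lambda$ whose curvature is supported on $\Sigma$ and is strictly negative at each point of $\Sigma$. For $s\in\Lambda(\wt V)$, the fibrewise maximum of $\log\|s\|_V$ is subharmonic. By the maximum principle and the positivity of Green's functions, there is $\kappa>0$ with the following property. Whenever $x\in\Sigma$ lies in the interior of $V$, every section satisfies $\|s\|_h\le e^{-\kappa}\max_{\partial V}\|s\|_h$ above $x$. Given a $(\Sigma,\eps)$-generated metric, apply this at a point $x$ where its unit ball is largest with respect to $h$. We get $\eps\ge\kappa$, so $\Lambda$ is not positive.
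\end{proof}

\begin{proposition}\label{prop:approx}
After enlarging $D$, every nonzero bundle $E$ of degree zero has a nonzero generated gauge.
\end{proposition}
\begin{proof}
Embed $X$ in projective space. Enlarge $D$ to a union of pairwise disjoint transversal hyperplane sections whose equations span all linear forms. Let $z_j$ be the ratios of these equations. Near every point, a constant multiple of some $z_j$ can serve as the coordinate of a chart, and we use only such coordinates. For $m=\ell p^n$ let $X_m\to X$ be the normalized cover defined by the $m$-th roots of all $z_j$. The limit $X_\infty$ is a pro-finite-\'etale cover of $\cX$.

The Berkovich space of $X$ is an inverse limit of finite graphs. So there are affinoids $O_i$, each contained in a chart, whose interiors cover $X$ and whose triple intersections are empty. We take them so small that a fixed ample line bundle is trivial on each. The bases of $E$ on the towers of these charts give transition matrices $g_{ij}$ on $X_\infty$ over $O_i\cap O_j$. Fix an atlas subordinate to the $O_i$, with the same coordinates and bases.

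Let $\Sigma$ and $\eps$ be given. Approximate the $g_{ij}$ within $\eps$ by matrices defined on some $X_m$. There is no cocycle condition to check, so they define an algebraic bundle $E_m$ on $X_m$. For small $\eps$ the absolute values of the determinants are unchanged, so $E_m$ has degree zero on each component. The approximating matrices can be varied in a small polydisc with surjective Kodaira--Spencer map. The stack of bundles of degree zero on a connected curve is smooth and irreducible, and its semistable locus is open and nonempty. So we may assume that $E_m$ is semistable. Then $E_m$ and $\det E_m^\vee$ are nef.

The preimages of our charts give an atlas of $X_m$, whose towers are finite \'etale over the $\wt V$. By Example~\ref{ex:nef}(b) and Proposition~\ref{prop:positive}, $E_m$ has a metric on the preimage of $\Sigma$ which is $\eps$-generated on this atlas. Over each chart $V$ the chosen basis identifies $E$ with $E_m$ on $X_\infty$. For $x\in\Sigma\cap V$, transport the metric to $E_x$ at all geometric points of $X_\infty$ over $x$, and let $\psi_{V,x}$ be the supremum. By \eqref{eq:trace} and translation under the Galois group of $\wt V$, the gauge $\psi_V$ is $(\Sigma,2\eps)$-generated on $V$.

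Scale the metric of $E_m$ so that the maximum of all $\psi_V$, on fixed bases at the Shilov points of the charts, is $1$. Then pass to the limit in $(\Sigma,\eps)$ by Lemma~\ref{lem:limit}. On an overlap, the two identifications of $E$ with $E_m$ differ by $1+O(\eps)$, and the gauges are bounded. So the limits agree on overlaps. They define a nonzero gauge which is generated on a refinement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Let $E$ come from a representation. Then $\det E$ is positive, and so is $\det S^\vee$ for every subbundle $S$. By Lemma~\ref{lem:degree}, $E$ is semistable of degree zero.

For the converse we may enlarge $D$ as in Proposition~\ref{prop:approx}. This does not change subbundles or degrees, and Proposition~\ref{prop:descent} takes us back. By Propositions~\ref{prop:approx} and~\ref{prop:sub}(ii), $E$ has a subbundle $S\ne0$ with a generated metric. By Lemma~\ref{lem:degree} and semistability, $\deg S=0$. The same two propositions then give a generated metric on $\det S^\vee$. So $S$ is pro-finite-\'etale by Corollary~\ref{cor:rec}. The quotient $E/S$ is semistable of degree zero, and we conclude by induction and Lemma~\ref{lem:pfe}(iii).
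\end{proof}

\begin{example}\label{ex:HT}
Let $U$ be a hyperbolic curve over $\overline\Q_p$, and let $\omega$ be a square root of $\Omega^1_X(\log D)$ on $\cX$. Ignoring Tate twists, the logarithmic Faltings extension gives an exact sequence
\[
0\to\omega^{-1}\to E\to\omega\to0 .
\]
Its geometric Sen operator \cite{RC} induces an isomorphism $\omega\to\omega^{-1}\otimes\Omega^1_X(\log D)$. Subbundles are stable under this operator, so $\omega^{-1}$ is the only one of rank one. It has negative degree, so Theorem~\ref{thm:curves} gives a representation $\rho\colon\pi_1(U)\to\mathrm{SL}_2(\Cp)$ with $E=\LL_\rho\otimes\cO$. The quotient $\omega$ then defines a $\rho$-equivariant map $\wt\cX\to\mathbb P^1$ which pulls $\cO(1)$ back to $\omega$. The Sen operator has nonzero residues, so the monodromy of $\rho$ at every puncture has infinite order. For proper curves such a map was constructed in \cite{XZ}, for a suitable lift of the curve in place of the canonical one.
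\end{example}

\end{document}
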